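\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\DKL}{\mathcal{D}_{\mathrm{KL}}}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\law}{law}

\title{The Round Complexity of Parallel Sampling via Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to polylogarithmic factors, how many rounds of queries are needed to sample an arbitrary distribution from its conditional marginals. Anari et al.\ gave a sampler on $[q]^n$ with $O(\sqrt{n\log q}\,\log^3 n)$ expected rounds, while the best lower bound was $\widetilde\Omega(n^{1/3})$. We improve both bounds. We give an exact sampler with $O(\sqrt{n\log q})$ rounds and $O(n)$ queries in expectation, and with $O(n^2)$ queries it saves a further factor $\sqrt{\log n}$. We then prove that every algorithm making polynomially many queries needs $\Omega(\sqrt n/\log^6 n)$ rounds, even on $\{0,1\}^n$, with an exact counting oracle and constant total variation error. The optimal exponent is therefore $1/2$. The same construction gives an $\widetilde\Omega(\sqrt n)$ lower bound for diffusion sampling with a denoiser that has inverse-polynomial error at every input.

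The hard distributions encode cliques in a random graph with heavy-tailed vertex weights. We first analyze them under a slightly noisy oracle. We then remove the noise by a general reduction: after a random perturbation of the target, exact counting queries can be simulated by approximate ones without extra rounds.
\end{abstract}

\section{Introduction}

Generating one coordinate at a time from conditional probabilities is the classical reduction from sampling to counting \cite{JVV86}, and it is also how autoregressive models produce their output. Diffusion models follow the same pattern, with Gaussian observations in place of coordinates. Both procedures are sequential, although the oracles they call can be evaluated at many inputs at once. We study how much time this parallelism can save.

\paragraph{Autoregressive generation.}
For a distribution $\mu$ on $[q]^n$, the \emph{coordinate denoiser} takes a partial assignment $x_S$ and an index $i\notin S$, and returns the law of $X_i$ given $X_S=x_S$, where $X\sim\mu$. Anari, Gao and Rubinstein \cite{AGR24} showed that $\widetilde O(n^{2/3})$ rounds of queries suffice to sample, and that $\widetilde\Omega(n^{1/3})$ rounds are necessary with polynomially many queries. Anari, Baronio, Chen, Haqi, Koehler, Li and Vuong \cite{ABC25} lowered the upper bound to $O(\sqrt{n\log q}\,\log^3n)$ rounds and $O(n\log n)$ queries in expectation. Their method, autospeculation, uses the oracle to draft its own guesses.

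\paragraph{Denoising diffusion.}
For a distribution $\mu$ on $\R^n$, the \emph{Gaussian denoiser} is
\[
f(t,y)=\E_{X\sim\mu,\;g\sim\cN(0,tI)}[X\mid tX+g=y].
\]
For boundedly supported $\mu$, the same paper samples approximately from $\mu*\cN(0,\delta I)$ in $\widetilde O(\sqrt n)$ rounds. It also notes that a small uniform error in $f$ can be tolerated. These results leave the following question.
\begin{quote}
Is $\sqrt n$ a limit of autospeculation, or a limit of the oracles themselves?
\end{quote}

We show that it is a limit of the oracles. Our first result removes the logarithmic losses from the autoregressive upper bound.

\begin{theorem}[Informal, upper bound for any-order autoregressive oracles]\label{thm:i-upper}
For every integer $P\ge2$, one can sample exactly from any distribution on $[q]^n$ with $O(1+\sqrt{n\log q/\log P})$ rounds and $O(nP)$ coordinate denoiser queries in expectation.
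\end{theorem}

Taking $P=2$ saves a factor $\log^3n$ in rounds and $\log n$ in queries over \cite{ABC25}. Taking $P=n$ gives $O(\sqrt{n/\log n})$ rounds on a fixed alphabet. The formal statement is Theorem~\ref{thm:upper}. Our main result is that no polynomial improvement is possible.

\begin{theorem}[Informal, lower bound for any-order autoregressive oracles]\label{thm:i-lower}
Sampling every distribution on $\{0,1\}^n$ to total variation error $1/2$, with polynomially many exact queries, requires $\Omega(\sqrt n/\log^6n)$ rounds in expectation.
\end{theorem}

The algorithm may use unlimited computation and receives answers of infinite precision. The bound remains $n^{1/2-o(1)}$ with $2^{n^{o(1)}}$ queries; see Theorem~\ref{thm:lower}. The same instances are hard for diffusion.

\begin{theorem}[Informal, lower bound for denoising diffusion oracles]\label{thm:i-diffusion}
Suppose that $\mu$ is supported on $\{\pm1\}^n$ and its Gaussian denoiser is available with inverse-polynomial error at every input. Sampling from $\mu*\cN(0,I/(2\ln n))$ to constant error, with polynomially many queries, requires $\Omega(\sqrt n/\log^{3/2}n)$ rounds in the worst case.
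\end{theorem}

This matches the robust diffusion bound of \cite{ABC25} up to polylogarithmic factors; see Theorem~\ref{thm:diffusion}. Unlike Theorem~\ref{thm:i-lower}, it needs the oracle to be approximate. We prove no lower bound for the exact Gaussian denoiser.

\subsection{Related work}

The lower bound of \cite{AGR24} follows the one of Karp, Upfal and Wigderson for parallel search \cite{KUW88}. Both divide the coordinates into blocks that must be discovered in a prescribed order. To our knowledge, $\widetilde\Omega(n^{1/3})$ has remained the best bound for unrestricted algorithms with a counting oracle. Recent lower bounds for masked diffusion, such as \cite{WLLL26}, concern samplers that commit to independent draws in each round. They do not apply to algorithms that verify and reject.

For diffusion, Xun and Price \cite{XP26} prove that $\widetilde\Omega(\sqrt n)$ score queries are needed in total. They use random codebooks whose rate is hidden, an idea that we also use. Their bound does not limit parallel rounds. Kou and Wang \cite{KW26} prove round lower bounds of $\widetilde\Omega(n^{1/3})$ for smooth near-isotropic Gaussian mixtures, and $\Omega(n)$ for boxes with exponentially large aspect ratio. Their oracles are accurate in mean square. Theorem~\ref{thm:i-diffusion} concerns a different class of targets, with polynomially related scales, and it holds under the stronger promise of uniform accuracy.

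Our algorithm combines three existing ideas. Speculative decoding \cite{LKM23} with drafts made from the oracle's own marginals comes from \cite{AGR24,ABC25}, and was applied to diffusion in \cite{HDSA25}. The acceptance rule is the block verification of Sun et al.\ \cite{Sun25}. Entropy telescoping along a random order is the pinning argument of \cite{Mon08,RT12}. What we add is a version of block verification with a higher threshold, and its analysis as a stopping rule.

The lower bound uses the Laplace mechanism of differential privacy \cite{DMNS06} as a proof device. Finding cliques in few rounds was studied, with edge queries, by Feige et al.\ \cite{FGNRT20}. The recursion in Lemma~\ref{lem:expansion} is inspired by the Sauer--Shelah argument and by the partial identification of Wigderson and Yehudayoff \cite{WY16}.

\subsection{Techniques}

\paragraph{The algorithm.}
We use a product speculation until its likelihood ratio against the target exceeds a random threshold of size at least $P$. Block verification samples this stopped path exactly in $O(1)$ expected rounds. Each threshold crossing accounts for $\Omega(\log P)$ units of KL divergence. If speculations are confined to blocks of length $B$, only $B\log q$ units are available, so there are $O(n/B+B\log q/\log P)$ stages.

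\paragraph{The hard instance.}
In the earlier constructions, $K$ blocks of length $b$ become determined at $K$ different densities of pinned coordinates. Separating these thresholds from their random fluctuations requires $K\lesssim\sqrt b$, which gives $K\approx n^{1/3}$.

We do not impose an order. Each block has a hidden codebook, and codewords from different blocks are compatible with a small probability $2^{-\kappa}$. A typical sample contains $\Omega(K)$ pairwise compatible codewords, so codewords found separately can almost never be combined. It remains to stop one query from finding many compatible codewords at once. For this, the logarithm of a codeword's weight is spread evenly over $R=\Theta(b)$ scales, and a query singles out only the codewords near one scale. Fixing a codeword moves that scale by $\kappa$ in each other block. Heuristically, one discovery then triggers $K\kappa/R$ further ones, and the process dies out if $R\gg K\kappa$. This permits $K\approx b\approx\sqrt n$, up to logarithms. The proof tracks the overlap of two independent conditional samples, and shows that it grows by at most $\kappa$ per round.

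\paragraph{Exact answers.}
The low-order digits of an exact count could reveal the codebooks. We hide them by mixing the target, with random weights, over all ways of overwriting a few coordinates. The difficulty is that linear combinations of answers might cancel this perturbation. Lemma~\ref{lem:expansion} rules this out for any sparse combination of subcubes.

Section~\ref{sec:alg} gives the algorithm. Section~\ref{sec:product} proves the lower bound for a noisy oracle, and Sections~\ref{sec:exact} and~\ref{sec:diffusion} apply it to the two denoisers.

\section{Preliminaries}

A \emph{$(T,Q)$-algorithm} is a randomized algorithm that makes $T$ rounds of at most $Q$ queries each. The queries of a round depend only on its coins and on the answers from earlier rounds. We extend every algorithm so that it respects these limits on arbitrary sequences of real answers. Implicit constants are absolute, and $o(1)$ refers to $n\to\infty$.

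A \emph{subcube} is a string $s\in\{0,1,*\}^n$. Its indicator is $\one_s(x)=\prod_ke_{s_k}(x_k)$, where $e_0(u)=1-u$, $e_1(u)=u$ and $e_*(u)=1$. The \emph{exact counting oracle} returns $\mu(s)=\E_\mu\one_s$. A coordinate denoiser query on $\{0,1\}^n$ can be answered by two parallel counting queries, so lower bounds for counting apply to it.

Entropy $H$ and divergence $\DKL$ use natural logarithms. We need two standard facts. If $\xi,\xi'$ are random distributions on a finite set and $\E[\xi'\mid\xi]=\xi$, then
\begin{equation}\label{eq:klmart}
\E\,\DKL(\xi'\,\|\,\xi)=\E H(\xi)-\E H(\xi').
\end{equation}
For one-dimensional Gaussians,
\begin{equation}\label{eq:gauss}
\dTV\bigl(\cN(m_1,\sigma_1^2),\cN(m_2,\sigma_2^2)\bigr)=O\bigl((|m_1-m_2|+|\sigma_1-\sigma_2|)/\sigma_1\bigr).
\end{equation}

\section{Autospeculation with block verification}\label{sec:alg}

\begin{theorem}\label{thm:upper}
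For every integer $P\ge2$ there is an algorithm that, given the coordinate denoiser of a distribution $\mu$ on $[q]^n$, outputs an exact sample from $\mu$. It uses $O(1+\sqrt{n\log q/\log P})$ rounds and $O(nP)$ queries in expectation.
\end{theorem}

Permute the coordinates uniformly at random, and let $X$ denote a sample from the permuted distribution. Divide $[n]$ into consecutive blocks of length $B$, with the last possibly shorter. The algorithm extends a prefix in \emph{stages}.

Suppose a stage starts from $X_{\le i}=x$, with $m\ge1$ coordinates left in the current block. For $k\le m$ and $y\in[q]^k$, put
\[
\nu_k=\law(X_{i+k}\mid X_{\le i}=x),\qquad \nu(y)=\prod_{j\le k}\nu_j(y_j),\qquad L(y)=\frac{\mu_x(y)}{\nu(y)},
\]
where $\mu_x(y)$ is the conditional probability that the next $k$ symbols are $y$. We consider only strings with $\nu(y)>0$. These include all strings with $\mu_x(y)>0$.

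\begin{definition}[Ideal stage]
Draw $U$ uniformly from $[0,1]$, and generate symbols sequentially from their true conditional laws. Stop with a \emph{cut} as soon as the generated string $y$ has $L(y)>P/U$. If this never happens, stop without a cut after $m$ symbols.
\end{definition}

Let $s(y)$ be the minimum of $1$ and of $P/L(y')$ over all prefixes $y'$ of $y$, including $y$. The ideal stage outputs $ya$ with a cut with probability $\mu_x(ya)(s(y)-s(ya))$. It outputs $y\in[q]^m$ without a cut with probability $\mu_x(y)s(y)$. Ideal stages only pause the sequential sampler, so concatenating them gives an exact sample.

\subsection{Correctness}

For $|y|=k<m$ define, starting from $p(\emptyset)=1/P$,
\[
p(ya)=\min\Bigl\{1,\frac{p(y)\mu_x(a\mid y)}{\nu_{k+1}(a)}\Bigr\},\qquad
r(y,a)=\bigl(p(y)\mu_x(a\mid y)-\nu_{k+1}(a)\bigr)_+,\qquad r(y)=\sum_ar(y,a).
\]
If $\mu_x(y)=0$ then $p(y)=0$, so the oracle's answer at such a prefix is irrelevant. A \emph{trial} is the following procedure. For $P=1$ it is essentially the rule of \cite{Sun25}.
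\begin{enumerate}
\item Draw $Y\sim\nu_1\otimes\dots\otimes\nu_m$. In one round, query $\mu_x(\cdot\mid Y_{\le k})$ for all $k<m$.
\item With probability $p(Y)$, return $Y$ without a cut.
\item For $k=m-1,\dots,0$, put $y=Y_{\le k}$. With probability $r(y)/(1-p(y)+r(y))$, where $0/0=0$, draw $a$ proportionally to $r(y,a)$ and return $ya$ with a cut.
\item If nothing has been returned, fail.
\end{enumerate}

\begin{proposition}\label{prop:trial}
A trial succeeds with probability $1/P$. Conditioned on success, its output has the law of the ideal stage.
\end{proposition}
\begin{proof}
Regard step 2 as index $k=m$. We have $\sum_a\nu_{k+1}(a)p(ya)=p(y)-r(y)$. By downward induction on $k$, given $Y_{\le k}=y$, the trial returns at an index at least $k$ with probability $p(y)$. For $k<m$ it returns at index exactly $k$ with probability $r(y)$. Taking $k=0$ gives the success probability.

Induction on $|y|$ gives $\nu(y)p(y)=\mu_x(y)s(y)/P$. For $|y|=m$, this is the probability of returning $y$ without a cut. The probability of returning $ya$ with a cut is
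\[
\nu(y)r(y,a)=\nu(y)p(y)\mu_x(a\mid y)-\nu(ya)p(ya)=\mu_x(ya)\bigl(s(y)-s(ya)\bigr)/P.\qedhere
\]
\end{proof}

To run a stage, query $\nu_1,\dots,\nu_m$. Then run batches of $P$ independent trials, each batch in parallel, and keep the first successful trial. A batch succeeds with probability at least $1-1/e$. Thus a stage has the ideal law and costs $O(1)$ rounds and $O(PB)$ queries in expectation, whatever its starting point.

\subsection{Bounding the number of rounds}

\begin{lemma}\label{lem:stages}
For $B\le n$, the number $S$ of stages satisfies $\E S=O(n/B+B\log q/\log P)$.
\end{lemma}
\begin{proof}
We analyze ideal stages. Let $L_j$ be the final likelihood ratio in stage $j$, and put $D=\E\sum_{j\le S}\ln L_j$.

Given the start of a stage and its variable $U$, the possible outputs are prefix-free. Hence the conditional expectation of $1/L_j$ is at most $1$. We always have $\ln L_j\ge-1/(eL_j)$, and $\ln L_j\ge\ln P$ after a cut. At most $\lceil n/B\rceil$ stages have no cut, so
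\begin{equation}\label{eq:Dlower}
D\ge(\E S-\lceil n/B\rceil)\ln P-\E S/e.
\end{equation}

For an upper bound, let $\xi_{k,i}=\law(X_k\mid X_{\le i})$ for $i<k$. Because the permutation is uniform, $H_i=\E H(\xi_{k,i})$ does not depend on $k>i$. Moreover $\ln q\ge H_0\ge\dots\ge H_{n-1}\ge0$. Let $i(k)$ be the length of the prefix from which the stage containing $k$ starts. It is determined before $X_k$ is drawn, so
\[
D=\sum_{k=1}^n\E\,\DKL(\xi_{k,k-1}\,\|\,\xi_{k,i(k)}).
\]

Fix $k$, and suppose its block starts at $g+1$. Let $\tau_j$ be the prefix length after $j$ stages, with $\tau_j=n$ for $j\ge S$, and put $t_j=\min\{\max\{\tau_j,g\},k-1\}$. These are stopping times for the martingale $(\xi_{k,i})_{i<k}$, with the permutation and all the variables $U$ known at the outset. The divergence above is one of the nonnegative terms of $\sum_j\DKL(\xi_{k,t_{j+1}}\|\xi_{k,t_j})$. By optional stopping and \eqref{eq:klmart}, this sum has expectation $H_g-H_{k-1}$. The block therefore contributes at most $B(H_g-H_{\min\{g+B,n-1\}})$ to $D$. Summing over blocks gives $D\le B\ln q$. Combine this with \eqref{eq:Dlower} and $\ln P-1/e=\Omega(\ln P)$.
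\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Put $\rho=\ln q/\ln P$ and $B=\min\{n,\lceil\sqrt{n/\rho}\rceil\}$. If $\rho\ge n$, then $B=1$ and $S=n$. Otherwise $B\rho\le4n/B$, and Lemma~\ref{lem:stages} applies. In both cases $\E S=O(n/B)$, and $n/B\le1+\sqrt{n\rho}$. The expected number of queries is $O(PB)\cdot\E S=O(nP)$.
\end{proof}

\section{A lower bound for noisy product queries}\label{sec:product}

Throughout this section $n$ is large, $Q\ge n$, and $\ell$ is an integer with $2^\ell\ge nQ$. Set
\[
\kappa=24\ell,\qquad K=\bigl\lfloor\sqrt{n/(120\kappa)}\bigr\rfloor,\qquad R=40\kappa K,\qquad b=3R.
\]
We assume $K\ge20\kappa$. Since $Kb\le n$, a string $x\in\{0,1\}^n$ can be divided into blocks $x^{(1)},\dots,x^{(K)}\in\{0,1\}^b$ and some leftover bits.

\subsection{The hard distribution}

\begin{definition}[Random instance]
The vertices are the pairs $(j,z)\in[K]\times\{0,1\}^b$, and $(j,z)$ belongs to block $j$. An instance $I$ consists of the following independent variables.
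\begin{itemize}
\item For each vertex $v$, a weight $W_v$. It equals $2^r/R$ with probability $2^{-r}$, for each $r\in\{R+1,\dots,2R\}$, and equals $0$ otherwise.
\item For each unordered pair $uv$ in different blocks, a weight $E_{uv}$. It equals $2^\kappa$ with probability $2^{-\kappa}$, and equals $0$ otherwise.
\end{itemize}
Put $E_{uv}=0$ within a block. A set $C$ of vertices has weight $w(C)=\prod_{v\in C}W_v\prod_{uv\subseteq C}E_{uv}$, and is a \emph{clique} if $w(C)>0$. The \emph{rank} of $x\in\{0,1\}^n$ is the size of the largest clique contained in $\{(j,x^{(j)}):j\in[K]\}$.
\end{definition}

All the random weights have mean $1$. Changing one bit of $x$ changes its rank by at most $1$. The property of the vertex weights that we exploit is that, for every function $\psi$,
\begin{equation}\label{eq:sizebias}
\E[W_v\psi(W_v)]=\frac1R\sum_{r=R+1}^{2R}\psi(2^r/R).
\end{equation}

\begin{definition}[Product queries]
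A \emph{product query} is a nonnegative function $h$ on the vertices whose sum over each block is at most $1$. Write $h(C)=\prod_{v\in C}h(v)$, and define
\[
Z_I(h)=\sum_Cw(C)h(C),\qquad \PP_{I,h}(C)=\frac{w(C)h(C)}{Z_I(h)}.
\]
The empty set contributes $1$ to $Z_I(h)$. The \emph{noisy oracle} returns $\ln Z_I(h)+\xi$, where $\xi$ is a fresh Laplace variable with density $e^{-|\xi|/\gamma}/(2\gamma)$ and $\gamma=2^{-2\ell}$.
\end{definition}

In any run with at most $2^\ell$ queries,
\begin{equation}\label{eq:noise}
\Pr[\text{some }|\xi|>2^{-\ell}]\le2^\ell e^{-2^\ell}=o(1).
\end{equation}

Let $h_0\equiv2^{-b}$. We define a distribution $\pi_I$ on $\{0,1\}^n$ as follows. Draw $C\sim\PP_{I,h_0}$, set $x^{(j)}=z$ for each $(j,z)\in C$, and choose all other bits uniformly. Consider a nonzero function $\phi(x)=\prod_i\phi_i(x_i)$ with $\phi_i\ge0$. Let $h_\phi(j,\cdot)$ be the probability vector proportional to the product of the $\phi_i$ over block $j$. Summing over $C$ gives
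\begin{equation}\label{eq:product}
\E_{\pi_I}\phi=\Bigl(2^{-n}\sum_x\phi(x)\Bigr)\frac{Z_I(h_\phi)}{Z_I(h_0)}.
\end{equation}

\begin{lemma}\label{lem:typical}
With probability $1-o(1)$ over $I$, a sample from $\pi_I$ has rank at least $K/4$ with probability $1-o(1)$.
\end{lemma}

This is a routine second moment computation, deferred to Section~\ref{sec:deferred}. The rest of this section proves that high rank is out of reach in few rounds.

\begin{theorem}\label{thm:product}
Let $1\le T\le K/(20\kappa)$. A $(T,Q)$-algorithm with the noisy oracle outputs a string of rank at least $K/8$ with probability at most $2^{-\ell}$, over the instance, the noise and its coins.
\end{theorem}

Fix the algorithm's coins. After it outputs $x$, append a round $T+1$ containing, for each $j$, the query that is the indicator of the vertex $(j,x^{(j)})$. Pad every round to exactly $Q$ queries. Denote the queries by $h_1,\dots,h_N$ in order, where $N=(T+1)Q\le2^\ell$. We use three thresholds,
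\[
\theta=2^{-5\ell},\qquad\zeta=2^{-6\ell},\qquad\eta=2^{-8\ell}.
\]
Since $K+2\le2^\ell$, they satisfy $(K+2)\zeta\le\theta$ and $K\eta\le\zeta/2$.

The \emph{exposure} of a set $D$ at query $i$ is $m_i(D)=\PP_{I,h_i}[D\subseteq C]$. A vertex or pair is \emph{light} for a collection of queries if its exposure at each of them is at most $\theta$. We write $\PP^{\otimes2}_{I,h}$ for the law of two independent samples $C,C'$.

\subsection{Redrawing light objects}

Let $S$ be either a set of at most $K$ vertices, or a set consisting of one pair from different blocks. Let $I-S$ be $I$ with the weights of the members of $S$ set to zero. Then $\PP_{I-S,h}$ is $\PP_{I,h}$ conditioned on $C$ containing no member of $S$. Let $I^S$ be obtained from $I$ by independently redrawing the weights of the members of $S$. When $S$ consists of vertices, we also redraw every $E_{uv}$ with $v\in S$.

\begin{lemma}[Switching]\label{lem:switch}
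Fix $S$ and $i$, and let $Y$ be the first $i$ answers on $I$. Let $F(I,Y)\ge0$ vanish unless every member of $S$ is light for the first $i$ queries. Then
\[
\E F(I,Y)\le4\,\E\bigl[\one\{I=I-S\}\,F(I^S,Y)\bigr].
\]
On the right, $Y$ is still generated from $I$, so it is independent of the redrawn weights.
\end{lemma}
\begin{proof}
Let $p_I(y)$ be the density of $Y$ on instance $I$. A value $y$ determines the first $i$ queries. If $F(I,y)>0$, each of them satisfies $1-K\theta\le Z_{I-S}(h)/Z_I(h)\le1$. The form of the Laplace density then gives
\[
p_I(y)\le e^{2NK\theta/\gamma}\,p_{I-S}(y)\le2p_{I-S}(y).
\]
Thus $\E F(I,Y)\le2J$, where $J=\E_I\int F(I,y)\,p_{I-S}(y)\,dy$. The density $p_{I-S}$ depends only on weights that are not redrawn. Hence the expectation on the right of the lemma equals $\Pr[I=I-S]\cdot J$. Finally, $\Pr[I=I-S]\ge1-\max\{K2^{-R},2^{-\kappa}\}\ge1/2$.
\end{proof}

\subsection{Cliques are exposed together}

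We first show that vertices found separately do not form cliques by accident. For a pair $uv$, let $i(uv)$ be the first $i$ with $m_i(\{u,v\})>\theta$, or $N$ if there is none. Say that $v$ \emph{needs} $u$ if
\[
\PP_{I,h_i}[v\in C,\ u\notin C]\le\eta\qquad\text{for all }i\le i(uv).
\]
Let $\cE_1$ be the event that, in every pair with $E_{uv}>0$, some endpoint needs the other.

\begin{lemma}\label{lem:E1}
The event $\cE_1$ fails with probability at most $4\cdot2^{-3\ell}$.
\end{lemma}
\begin{proof}
Suppose that $uv$ violates $\cE_1$ and $i(uv)=i$. Then $E_{uv}>0$, and $uv$ is light for the first $i-1$ queries. In the instance $I-\{uv\}$, each of $u$ and $v$ has exposure greater than $\eta$ at one of $h_1,\dots,h_i$. These queries are determined by the first $i-1$ answers.

Apply Lemma~\ref{lem:switch} to the indicator of these properties, with $S=\{uv\}$. The probability is at most $4\cdot2^{-\kappa}\Pr[u,v\in V^*]$, where $V^*$ is the set of vertices with exposure greater than $\eta$ at some query in $I$. The vertex exposures at one query sum to at most $K$, so $|V^*|\le NK/\eta\le2^{10\ell}$. Summing over $uv$ and $i$ gives at most $4\cdot2^{-\kappa}\cdot2^{20\ell}N\le4\cdot2^{-3\ell}$.
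\end{proof}

\begin{lemma}\label{lem:together}
Assume $\cE_1$, and let $0<\alpha\le\theta$. Let $A$ be a nonempty clique, each of whose vertices has exposure greater than $\alpha$ at one of the first $i_0$ queries. Then $m_i(A)\ge\alpha-\zeta/2$ for some $i\le i_0$.
\end{lemma}
\begin{proof}
For $v\in A$, let $i(v)$ be the first query at which its exposure exceeds $\alpha$. Then $i(uv)\ge\max\{i(u),i(v)\}$. Make $A$ a tournament by choosing orientations $v\to u$ such that $v$ needs $u$.

Let $A_0$ be the set of vertices from which all of $A$ is reachable. It is nonempty because a tournament has a Hamiltonian path. No edge enters $A_0$ from outside. Choose $v\in A_0$ minimizing $i(v)$, and put $i=i(v)$. There is a spanning tree directed away from $v$ whose edges all have their tails in $A_0$: reach $A_0$ by paths within $A_0$, and reach every other vertex directly from $v$. Each tree edge $uu'$ therefore satisfies $i(uu')\ge i$.

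If $v\in C$ but $A\not\subseteq C$, some tree edge has its tail in $C$ and its head outside $C$. Each edge does so with $\PP_{I,h_i}$-probability at most $\eta$. Hence $m_i(A)\ge\alpha-K\eta\ge\alpha-\zeta/2$.
\end{proof}

\subsection{Bounding the progress in one round}

Our goal is to show that, with high probability, every query $h$ of every round $t$ satisfies
\begin{equation}\label{eq:overlap}
\PP^{\otimes2}_{I,h}\bigl[\,|C\cap C'|>t\kappa\,\bigr]\le\zeta^2/8.
\end{equation}
We need two more events. The first bounds the weight of a new vertex that extends a nearly largest exposed clique.

For a round $t$ and an integer $k\ge1$, let $\cA_{t,k}(I)$ consist of the empty set and all sets $A$ with $|A|\ge(t-1)\kappa-k$ such that some query $h'$ of a round before $t$ satisfies
\begin{equation}\label{eq:family}
\PP^{\otimes2}_{I,h'}\bigl[A\subseteq C\cap C',\ |C\cap C'|\le(t-1)\kappa\bigr]\ge\zeta^2/8.
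\end{equation}
The queries are held fixed when we vary $I$ in this notation. An overlap of size at most $(t-1)\kappa$ contains at most $(K+1)^k$ sets of the required size. So, for every instance,
\begin{equation}\label{eq:familysize}
|\cA_{t,k}(I)|\le1+8N(K+1)^k/\zeta^2\le9\cdot2^{14k\ell}.
\end{equation}
Let $\cE_2$ be the following event. For every round $t$, query $h$ of that round, integer $k\ge1$, vertex $v$ that is light for all earlier rounds, and set $A\in\cA_{t,k}(I-\{v\})$,
\begin{equation}\label{eq:cap}
W_v\,h(v)\prod_{u\in A}E_{uv}\le2^{\kappa k}.
\end{equation}

\begin{lemma}\label{lem:E2}
The event $\cE_2$ fails with probability at most $72\cdot2^{-8\ell}$.
\end{lemma}
\begin{proof}
Fix the index of the query, $k$ and $v$. Apply Lemma~\ref{lem:switch} with $S=\{v\}$ and with the answers from rounds before $t$, which determine $h$. Take $F$ to be the number of sets $A$ violating \eqref{eq:cap} if $v$ is light, and $0$ otherwise.

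The family $\cA_{t,k}(I^S-S)$ does not depend on the redrawn weights. For each of its members, the left side of \eqref{eq:cap} has expectation at most $h(v)$ over those weights. Markov's inequality and \eqref{eq:familysize} give $\E F\le36\cdot2^{-10k\ell}\,\E h(v)$. Now use $\sum_vh(v)\le K$, and sum over $k\ge1$ and the $N$ queries.
\end{proof}

The second event says that many new vertices obeying this bound rarely occur in both samples. Let $h$ be a query of round $t$. Consider a set $B$ of $k>\kappa$ vertices from distinct blocks, and an integer $0\le a<K$. Call $(B,a)$ \emph{active} if every $v\in B$ is light for all earlier rounds and satisfies
\[
z_v:=2^{\kappa a}\,W_v\,h(v)\le2^{\kappa k}.
\]
Define
\[
\Sigma_h=\sum_{(B,a)\text{ active}}\PP^{\otimes2}_{I,h}\bigl[B\subseteq C\cap C',\ |C\cap C'|=a+|B|\bigr].
\]
Let $\cE_3$ be the event that $\Sigma_h\le\zeta^2/8$ for all $N$ queries.

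\begin{lemma}\label{lem:E3}
For each query, $\E\Sigma_h\le4K2^{-\kappa}$. Consequently $\cE_3$ fails with probability at most $32\cdot2^{-10\ell}$.
\end{lemma}
\begin{proof}
Fix $(B,a)$ with $|B|=k$. Apply Lemma~\ref{lem:switch} to its term in $\Sigma_h$, with $S=B$ and the answers from earlier rounds. Condition on these answers, on an instance $I$ with $I=I-B$, and on the redrawn vertex weights. We write the latter as $W_v$ for $v\in B$. Only the pair weights incident to $B$ remain random. Put
\[
X=\PP^{\otimes2}_{I^B,h}\bigl[B\subseteq C\cap C',\ |C\cap C'|=a+k\bigr],\qquad \Omega=\prod_{v\in B}W_vh(v).
\]
Every clique of $I$ is a clique of $I^B$ with the same weight, so $Z_{I^B}(h)\ge Z_I(h)$. We bound $\E X$ in two ways.

First, $X\le\PP_{I^B,h}[B\subseteq C]$. Write $C=B\cup D$ with $D$ disjoint from $B$. The expectation of its weight $w_{I^B}(C)h(C)$ is at most $\Omega\,w_I(D)h(D)$. Summing over $D$ and dividing by $Z_I(h)$ gives $\E X\le\Omega$.

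Second, write $C=B\cup D$ and $C'=B\cup D'$, where $|D\cap D'|=a$. In the product of the two weights, exactly $\binom k2+ka$ redrawn pair weights occur twice: those within $B$, and those between $B$ and $D\cap D'$. Each has second moment at most $2^\kappa$. The other redrawn pair weights have mean at most $1$. Summing over $D,D'$ and dividing by $Z_I(h)^2$ gives
\[
\E X\le\Omega^2\,2^{\kappa(\binom k2+ka)}\le\Omega\prod_{v\in B}\bigl(2^{\kappa k/2}z_v\bigr).
\]

Put $\beta=1/(\kappa k)$. Since $\min\{1,u\}\le u^\beta$ for $u\ge0$, the two bounds imply
\[
\E X\le\prod_{v\in B}W_v\,h(v)\,\bigl(2^{\kappa k/2}z_v\bigr)^\beta.
\]
Now average over the independent weights $W_v$, keeping the restrictions $z_v\le2^{\kappa k}$. When $h(v)>0$, the nonzero values of $z_v$ form a geometric progression with ratio $2$. By \eqref{eq:sizebias},
\[
\E\Bigl[W_v\,\one\{z_v\le2^{\kappa k}\}\bigl(2^{\kappa k/2}z_v\bigr)^\beta\Bigr]\le\frac1R\sum_{j\ge0}2^{3/2-\beta j}\le\frac{6\kappa k}R,
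\]
where we used $1-2^{-\beta}\ge\beta/2$.

Thus the term $(B,a)$ has expectation at most $4(6\kappa k/R)^k\,\E h(B)$. The sum of $h(B)$ over all sets of $k$ vertices from distinct blocks is at most $\binom Kk$. Also
\[
\binom Kk\Bigl(\frac{6\kappa k}R\Bigr)^k\le\Bigl(\frac{6e\kappa K}R\Bigr)^k\le2^{-k}.
\]
Summing over $a$ and $k>\kappa$ proves the first claim. By Markov's inequality, $\cE_3$ fails with probability at most $32NK2^{-\kappa}/\zeta^2\le32\cdot2^{-10\ell}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Assume $\cE_1$, $\cE_2$ and $\cE_3$, which hold together with probability at least $1-2^{-\ell}$. We prove \eqref{eq:overlap} by induction on $t$. Note that once \eqref{eq:overlap} holds through round $t$, every set with exposure at least $\zeta/2$ at a query of those rounds has size at most $t\kappa$.

Let $h$ be a query of round $t$, and let $C,C'$ be cliques whose overlap $O=C\cap C'$ has size greater than $t\kappa$. It suffices to find an active pair $(B,a)$ with $B\subseteq O$ and $a+|B|=|O|$. The left side of \eqref{eq:overlap} is then at most $\Sigma_h$, and $\cE_3$ applies.

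For $v\in O$, let $m^*(v)$ be its largest exposure in rounds before $t$, or $0$ if $t=1$. Since $|O|\le K$, there is a $j\in\{1,\dots,K+1\}$ such that no $m^*(v)$ lies in $(j\zeta,(j+1)\zeta]$. Put
\[
A=\{v\in O:m^*(v)>(j+1)\zeta\},\qquad B=O\setminus A,\qquad k=|B|.
\]
Every $v\in B$ has $m^*(v)\le j\zeta\le\theta$, so it is light for the earlier rounds. We claim that $k>\kappa$, and that $A\in\cA_{t,k}(I-\{v\})$ for every $v\in B$.

Both claims are immediate if $A$ is empty. Otherwise, apply Lemma~\ref{lem:together} with $\alpha=(j+1)\zeta\le\theta$. It gives a query $h'$ of an earlier round at which $A$ has exposure at least $(j+\frac12)\zeta$. By induction $|A|\le(t-1)\kappa$, so $k>\kappa$. Also $|A|=|O|-k\ge(t-1)\kappa-k$. For $v\in B$, a sample from $\PP_{I,h'}$ contains $A$ and avoids $v$ with probability at least $\zeta/2$. By \eqref{eq:overlap} for $h'$, with probability at least $\zeta^2/4-\zeta^2/8$ two independent samples both do so and have overlap at most $(t-1)\kappa$. Conditioning both samples to avoid $v$ can only increase this probability. This verifies \eqref{eq:family} in $I-\{v\}$, and proves the claims.

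Because $O$ is a clique, $\prod_{u\in A}E_{uv}=2^{\kappa|A|}$ for $v\in B$. The event $\cE_2$ now says that $(B,|A|)$ is active. This completes the induction.

Finally, consider a nonempty clique among the blocks of the output. Each of its vertices $v$ has exposure $W_v/(1+W_v)\ge1/2$ at its own query in round $T+1$. By Lemma~\ref{lem:together} with $\alpha=\theta$, the whole clique has exposure at least $\zeta/2$ at some query. Its size is therefore at most $(T+1)\kappa\le K/10$.
\end{proof}

\section{Lower bound for any-order autoregressive sampling}\label{sec:exact}

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that the following holds for all sufficiently large $n$. Let $Q\ge n$ and
\[
1\le T\le\frac{c\sqrt n}{(\log Q\,\log n)^3}.
\]
For every $(T,Q)$-algorithm with an exact counting oracle, there is a distribution $\mu$ on $\{0,1\}^n$, with full support, on which the algorithm's output has total variation distance at least $0.9$ from $\mu$.
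\end{theorem}

\begin{remark}
Suppose that a sampler has error at most $1/2$ on every distribution, and uses at most $\bar T$ rounds and $\bar Q$ queries in expectation. Stopping it after $10\bar T$ rounds or $10\bar Q$ queries increases the error by at most $0.2$. This gives Theorem~\ref{thm:i-lower}.
\end{remark}

\subsection{Expanding combinations of subcubes}

Call a distribution $\nu$ on $\{0,1\}^n$ \emph{smooth} if $\nu(x)\le(n-1)\nu(x')$ whenever $x$ and $x'$ differ in one bit. Changing one symbol of a subcube then changes its $\nu$-mass by a factor of at most $n$.

An \emph{overwrite} $\alpha=(J,y)$ replaces the coordinates $x_J$ by $y\in\{0,1\}^J$. Its size is $|J|$, which may be zero. Write $f^\alpha(x)=f(\alpha(x))$, and set
\[
\|f\|_{\nu,d}=\max_{\alpha\text{ of size at most }d}|\E_\nu f^\alpha|.
\]
The next lemma rewrites a sparse combination of subcubes so that its total mass, with no cancellation, is controlled by these few expectations.

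\begin{lemma}[Stable expansion]\label{lem:expansion}
Let $\cS$ be a set of fewer than $(3/2)^d$ subcubes. There are a set $\cS^+$ of at most $(n+1)^d$ subcubes and linear functionals $\beta_s$, depending only on $\cS$ and $d$, with the following property. For every $f$ in the span of $\{\one_s:s\in\cS\}$ and every smooth $\nu$,
\[
f=\sum_{s\in\cS^+}\beta_s(f)\one_s,\qquad\sum_{s\in\cS^+}|\beta_s(f)|\,\nu(s)\le\Lambda_d\|f\|_{\nu,d}.
\]
Here $\Lambda_d=(5n^{L_d+1})^d$ and $L_d=\lceil d\log_2(n+1)\rceil$, so $\Lambda_d=2^{O(d^2\log^2n)}$.
\end{lemma}
\begin{proof}
We induct on $d$. If $\cS$ is empty, as it is when $d=0$, there is nothing to prove.

For each coordinate $k$, let $c_k\in\{0,1,*\}$ be a most frequent symbol among the members of $\cS$. Define
\[
\rho_kf=\begin{cases}f|_{x_k=1}&\text{if }c_k=0,\\ f|_{x_k=0}&\text{if }c_k=1,\\ f|_{x_k=1}-f|_{x_k=0}&\text{if }c_k=*.\end{cases}
\]
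On coordinate $k$, this operator sends $e_{c_k}$ to zero and each of the other two functions to $\pm1$. So $\rho_kf$ lies in the span of a fixed set $\cS_k$ of at most $\frac23|\cS|$ subcubes. Also $\|\rho_kf\|_{\nu,d-1}\le2\|f\|_{\nu,d}$. Induction gives
\begin{equation}\label{eq:indexp}
\rho_kf=\sum_{s\in\cS_k^+}\beta_{k,s}(f)\one_s,\qquad\sum_{s\in\cS_k^+}|\beta_{k,s}(f)|\,\nu(s)\le2\Lambda_{d-1}\|f\|_{\nu,d}.
\end{equation}

Choose symbols $a_k\ne c_k$ independently and uniformly. Put $D_kf=\pm e_{a_k}(x_k)\rho_kf$, with the sign chosen so that $D_ke_{a_k}=e_{a_k}$, and put $\Pi_k=\mathrm{Id}-D_k$. Then $\Pi_k$ fixes $e_{c_k}$ and sends $e_{a_k}$ to zero. Since $e_*=e_0+e_1$, it sends the third function to $\pm e_{c_k}$. Thus $\Pi_k\one_s=0$ if $s_k=a_k$. Otherwise $\Pi_k\one_s$ is, up to sign, the indicator of $s$ with its $k$th symbol changed to $c_k$. Telescoping gives
\begin{equation}\label{eq:telescope}
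f=\beta(f)\one_c+\sum_{k=1}^n\pm e_{a_k}(x_k)\sum_{s\in\cS_k^+}\beta_{k,s}(f)\,\Pi_1\cdots\Pi_{k-1}\one_s,
\end{equation}
where $c=(c_1,\dots,c_n)$ and $\beta(f)\one_c=\Pi_1\cdots\Pi_nf$.

Suppose that $s$ differs from $c$ in at least $L_d$ of the first $k-1$ coordinates. Then $\Pi_1\cdots\Pi_{k-1}\one_s$ is nonzero with probability at most $2^{-L_d}$. There are at most $n(n+1)^{d-1}<2^{L_d}$ pairs $(k,s)$, so we can fix the $a_k$ so that all such terms vanish.

In each remaining term, the operators $\Pi_j$ change fewer than $L_d$ symbols of $s$. Multiplication by $e_{a_k}(x_k)$ then gives zero or a subcube of no larger mass. The resulting subcube therefore has mass at most $n^{L_d}\nu(s)$. By \eqref{eq:indexp}, the terms of the double sum in \eqref{eq:telescope} have total absolute mass at most
\[
\Delta=2n^{L_d+1}\Lambda_{d-1}\|f\|_{\nu,d}.
\]
Taking the expectation of \eqref{eq:telescope} gives $|\beta(f)|\nu(c)\le|\E_\nu f|+\Delta$. The total is at most $\|f\|_{\nu,d}+2\Delta\le\Lambda_d\|f\|_{\nu,d}$. The number of subcubes used is at most $1+n(n+1)^{d-1}\le(n+1)^d$.
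\end{proof}

\subsection{Simulating exact queries}

Fix $T\le n\le Q$. Put $N'=TQ+1$, and let $d=O(\log Q)$ be the least integer with $(3/2)^d>N'$. Let $M$ be the number of overwrites of size at most $d$, so $n\le M\le(2n+1)^d$. Draw $G\sim\cN(0,I_M)$, and give overwrite $\alpha$ the weight $\omega_\alpha=1+G_\alpha/M$. All weights are positive except with probability at most $\Pr[\|G\|^2\ge M^2]\le1/M$.

When they are positive, define $\nu^\omega$ by drawing $x\sim\nu$, drawing $\alpha$ with probability proportional to $\omega_\alpha$, and returning $\alpha(x)$. Then
\begin{equation}\label{eq:lambda}
\nu^\omega(s)=\frac{\lambda(\one_s)}{\lambda(1)},\qquad\text{where }\lambda(f)=\langle\omega,a(f)\rangle\text{ and }a(f)=(\E_\nu f^\alpha)_\alpha\in\R^M.
\end{equation}
If some weight is not positive, we still answer queries by this formula.

\begin{proposition}\label{prop:simulate}
There is an $\epsilon=2^{-O(d^2\log^2n)}$ with the following property. For every $(T,Q)$-algorithm $\mathsf A$ with an exact counting oracle, there is a $(T,(n+1)^dM)$-algorithm $\mathsf A'$ such that the following holds for every smooth $\nu$. If the counting queries of $\mathsf A'$ are answered for $\nu$ with relative error at most $\epsilon$, then its output is within $O(1/n)$ in total variation of the output of $\mathsf A$ on $\nu^\omega$, averaged over $\omega$.
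\end{proposition}
\begin{proof}
Put $\epsilon_0=(nN'M^2)^{-2}$ and $\epsilon=\epsilon_0/(\sqrt M\,n^d\Lambda_d)$. Fix the coins of $\mathsf A$ and the rule that produces the approximate answers. Add the subcube $*^n$ to the first round. By \eqref{eq:lambda}, it suffices to simulate the values $\lambda(\one_s)$.

\emph{Approximating $a$.}
In each round, let $\cS$ contain all queries so far, including those of the current round, and apply Lemma~\ref{lem:expansion}. For $s\in\cS^+$, the function $\one_s^\alpha$ is either zero or the indicator of a subcube of mass at most $n^d\nu(s)$. The simulator queries all these subcubes in one round. It substitutes the answers into
\[
a(f)_\alpha=\sum_{s\in\cS^+}\beta_s(f)\,\E_\nu\one_s^\alpha,
\]
and obtains a linear map $\tilde a$ on the span of $\cS$. Each coordinate has error at most $\epsilon n^d\Lambda_d\|f\|_{\nu,d}$, and $\|f\|_{\nu,d}\le\|a(f)\|$. Hence, on this span,
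\begin{equation}\label{eq:approx}
\|\tilde a(f)-a(f)\|\le\epsilon_0\|a(f)\|.
\end{equation}
The lemma also shows that $a(f)\ne0$ for every nonzero $f$ in the span, since a smooth distribution has full support.

\emph{Answering the queries.}
Process the queries of the round one at a time. Let $V$ be the span of all queries already processed, in this round or earlier. The values of $\lambda$ on $V$ are already fixed, so if $\one_s\in V$ we answer by linearity. Otherwise choose $f\in\one_s+V$ minimizing $\|\tilde a(f)\|$. Draw its value from
\begin{equation}\label{eq:simlaw}
\cN\bigl(\langle\one,\tilde a(f)\rangle,\ \|\tilde a(f)\|^2/M^2\bigr),
\end{equation}
where $\one$ is the all-ones vector, and answer $\one_s$ by linearity.

\emph{Comparison with the true answers.}
Let $\Pi$ be the orthogonal projection onto $a(V)$. The minimum of $\|a(\cdot)\|$ on $\one_s+V$ is $\|a(f)-\Pi a(f)\|$. The choice of $f$ and \eqref{eq:approx} give
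\[
\|a(f)-\Pi a(f)\|\ge\frac{1-\epsilon_0}{1+\epsilon_0}\|a(f)\|,\qquad\text{so}\qquad\|\Pi a(f)\|\le2\sqrt{\epsilon_0}\,\|a(f)\|.
\]
In the true experiment, the previous values are adaptively chosen linear measurements of $G$. They determine $\Pi G$, and leave the orthogonal component a standard Gaussian. The conditional law of $\lambda(f)$ is therefore
\[
\cN\bigl(\langle\one,a(f)\rangle+\langle\Pi G,\Pi a(f)\rangle/M,\ \|a(f)-\Pi a(f)\|^2/M^2\bigr).
\]
This law and \eqref{eq:simlaw} both have standard deviation $(1+O(\epsilon_0))\|a(f)\|/M$. Their means differ by at most $(\sqrt M\epsilon_0+2\sqrt{\epsilon_0}\|G\|/M)\|a(f)\|$. By \eqref{eq:gauss} and $\E\|G\|\le\sqrt M$, their expected total variation distance is $O(M^{3/2}\sqrt{\epsilon_0})$. Couple the two experiments one query at a time. They disagree with probability $O(N'M^{3/2}\sqrt{\epsilon_0})=O(1/n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
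Take $d$, $M$ and $\epsilon$ as above, and put $Q'=2(n+1)^dM$. Choose $\ell=\Theta(\log^2Q\log^2n)$ so that $2^\ell\ge nQ'$ and $\exp(2^{1-\ell})\le1+\epsilon$. Use the construction of Section~\ref{sec:product} with $Q'$ and $\ell$. For small enough $c$, the hypothesis on $T$ gives $1\le T\le K/(20\kappa)$.

Let $\nu_I$ be obtained from $\pi_I$ by flipping each bit independently with probability $1/n$. It is smooth. For a subcube $s$, we have $\nu_I(s)=\E_{\pi_I}\phi$, where $\phi(x)$ is the probability that flipping $x$ gives a point of $s$. This is a product function. By \eqref{eq:product}, two noisy product queries estimate $\nu_I(s)$. By \eqref{eq:noise}, all these estimates have relative error at most $\epsilon$ with probability $1-o(1)$.

The simulator of Proposition~\ref{prop:simulate} thus becomes a $(T,Q')$-algorithm for the noisy oracle. Theorem~\ref{thm:product} implies that the original algorithm, run on $\nu_I^\omega$, outputs a string of rank at least $K/8$ with probability $o(1)$, averaged over $I$ and $\omega$.

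A sample from $\nu_I^\omega$ differs from a sample from $\pi_I$ in at most $d+\mathrm{Bin}(n,1/n)$ bits. Since $d\le\ell\le K/480$, this is at most $K/8$ with probability $1-o(1)$. By Lemma~\ref{lem:typical}, for all but an $o(1)$ fraction of $(I,\omega)$, the distribution $\nu_I^\omega$ gives mass $1-o(1)$ to strings of rank at least $K/8$. Hence some $(I,\omega)$ with positive weights has total variation error $1-o(1)$. This distribution has full support because the empty overwrite has positive weight.
\end{proof}

\section{Lower bound for denoising diffusion}\label{sec:diffusion}

\begin{theorem}\label{thm:diffusion}
There is a constant $c>0$ such that the following holds for all sufficiently large $n$. Let $Q\ge n$, $0<\epsilon<1$, $0\le\delta\le1/(2\ln n)$, and
\[
1\le T\le\frac{c\sqrt n}{\log^{3/2}(Q/\epsilon)}.
\]
For every $(T,Q)$-algorithm there are a distribution $\mu$ on $\{\pm1\}^n$, with Gaussian denoiser $f$, and a fixed function $\hat f$ with $\sup_{t,y}\|\hat f(t,y)-f(t,y)\|\le\epsilon$, such that the algorithm's output with oracle $\hat f$ has total variation distance at least $0.9$ from $\mu*\cN(0,\delta I)$.
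\end{theorem}
\begin{proof}
Put $Q'=(n+1)Q$, and choose $\ell=\Theta(\log(Q/\epsilon))$ with $2^\ell\ge\max\{nQ',16\sqrt n/\epsilon\}$. Use Section~\ref{sec:product} with $Q'$ and $\ell$. For small enough $c$ we have $1\le T\le K/(20\kappa)$. Let $\mu$ be $\pi_I$ written with signs in place of bits. Since $\|X\|$ is constant on its support,
\[
f(t,y)_i=2\,\frac{\E_\mu[\one\{X_i=1\}e^{\langle y,X\rangle}]}{\E_\mu[e^{\langle y,X\rangle}]}-1.
\]
This does not depend on $t$. Its Jacobian in $y$ is a covariance matrix of norm at most $n$.

By \eqref{eq:product}, $n+1$ noisy product queries estimate $f(t,y)$. If all their noise variables have absolute value at most $2^{-\ell}$, the error is at most $2^{3-\ell}\sqrt n\le\epsilon/2$.

To obtain a fixed oracle, round $y$ to a point $y'$ of a fixed countable grid, with $\|y-y'\|\le\epsilon/(2n)$. Attach $n+1$ independent Laplace variables to each grid point. Let $\hat f(t,y)$ be the resulting estimate at $y'$ if these variables all have absolute value at most $2^{-\ell}$, and let it be $f(t,y')$ otherwise. Every realization of $\hat f$ has uniform error at most $\epsilon$. By \eqref{eq:noise}, a $(T,Q')$-algorithm with the noisy oracle simulates a run with $\hat f$, except with probability $o(1)$. It reuses its answer whenever a grid point repeats.

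By Theorem~\ref{thm:product}, the signs of the output have rank at least $K/8$ with probability $o(1)$, averaged over $I$ and $\hat f$. On the other hand, adding $\cN(0,\delta I)$ to a sign vector changes at most $ne^{-1/(2\delta)}\le1$ signs in expectation. By Lemma~\ref{lem:typical}, for all but an $o(1)$ fraction of $I$, the signs of a true sample have rank at least $K/8$ with probability $1-o(1)$. Averaging gives the required $I$ and $\hat f$.
\end{proof}

\section{Deferred proofs}\label{sec:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
Let $D$ be a random set that, independently in each block, takes nothing with probability $1/2$ and a uniform vertex otherwise. Then $Z_I(h_0)=2^K\,\E_Dw(D)$, and its mean over $I$ is $2^K$.

We have $\E W_v^2\le2^{2R}$, $\E E_{uv}^2=2^\kappa$ and $\kappa K\le R$. So two such sets satisfy
\[
\E_I[w(D)w(D')]\le\bigl(2^{2R+\kappa K/2}\bigr)^{|D\cap D'|}\le2^{5R|D\cap D'|/2}.
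\]
Independent $D$ and $D'$ share a vertex in a given block with probability at most $2^{-3R}$. Therefore
\[
\E Z_I(h_0)^2\le4^K(1+2^{-R/2})^K=4^K(1+o(1)).
\]
Chebyshev's inequality gives $Z_I(h_0)\ge2^{K-1}$ with probability $1-o(1)$.

The expected contribution to $Z_I(h_0)$ from sets of size less than $K/4$ is $2^K\Pr[\mathrm{Bin}(K,1/2)<K/4]\le2^Ke^{-K/8}$. By Markov's inequality, this contribution is at most $2^Ke^{-K/16}$ with probability $1-o(1)$. When both bounds hold, $\PP_{I,h_0}[|C|<K/4]\le2e^{-K/16}$. The rank of the sample is at least $|C|$, and $K\ge20\kappa\to\infty$.
\end{proof}

\end{document}
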